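\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{rem}[defi]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\HH}{\mathcal{H}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Blow-up in the kinetic granular media equation]{One-sided Lipschitz attraction and finite-time blow-up in the kinetic granular media equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The one-dimensional kinetic granular media equation is a Vlasov-type model in which grains at the same position interact through the velocity potential $|v|^\gamma/\gamma$. The physical exponent is $\gamma=3$. Benedetto, Caglioti and Pulvirenti obtained global solutions for small data in 1997, and it has remained open whether smooth solutions of finite mass can blow up.

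This paper answers the question for every $\gamma>1$: all smooth compactly supported data generate global classical solutions if, and only if, $\gamma\geq 4$. For $2<\gamma<4$, and in particular in the physical case, blow-up occurs with any prescribed mass, and the data that blow up before any given time are dense in $L^1$. The mechanism is a shadowing effect. A stream that crosses a small cluster of grains induces inside it an attraction with a jump kernel, like the one in the critical singular Kuramoto model. This force is one-sided Lipschitz regardless of the density, and it drives the cluster to a point in finite time.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A granular gas is a large collection of grains that lose part of their kinetic energy at each collision. Dissipation makes neighboring grains move together, and this favors the formation of dense clusters. In systems of finitely many grains it may even produce infinitely many collisions in finite time, a phenomenon called \textit{inelastic collapse}. A basic question is whether the kinetic description of the gas also develops singularities, or whether free transport disperses clusters fast enough to prevent them. See \cite{V} for an overview of the field.

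We shall consider the following equation for the distribution $f=f(t,x,v)\geq0$ of grains with position $x\in\RR$ and velocity $v\in\RR$:
\begin{equation}\label{E}
\left\{
\begin{array}{l}
\partial_tf+v\,\partial_xf+\partial_v(F[f]f)=0,\\[2pt]
f(0,\cdot,\cdot)=f_0.
\end{array}
\right.
\end{equation}
The friction force is local in space and reads
\begin{equation}\label{E-force}
F[f](t,x,v)=-\int_\RR\varphi(v-w)f(t,x,w)\,dw,\qquad \varphi(s)=|s|^{\gamma-2}s,\quad \gamma>1.
\end{equation}
A coupling constant $\lambda>0$ is often placed in front of the force. It is removed by replacing $f$ with $\lambda f$, so that its role is played here by the mass. The case $\gamma=3$ was derived in \cite{MY,BCP} as the formal limit of many nearly elastic particles on a line. Other exponents model restitution coefficients that depend on the impact velocity \cite{T}.

Let us recall what is known about the Cauchy problem. For $\gamma=3$, Benedetto, Caglioti and Pulvirenti \cite{BCP} proved local existence, and global existence under a smallness condition on the datum. Agueh \cite{A} extended the local theory to other potentials and higher dimensions. Agueh, Carlier and Illner \cite{ACI} found a global entropy bound in one dimension when $\varphi'$ is at most quadratic near the origin, which corresponds to $\gamma\geq4$. For $\gamma=2$, Agueh and Carlier \cite{AC} used a first integral to construct global measure solutions as a gradient flow, and discussed their concentration. More recently, Carrillo, Shu, Wang and Xu \cite{CSWX} investigated the blow-up problem numerically and constructed a solution of \textit{infinite} mass that blows up in finite time. At the particle level, collapse is known to be absent for small $\lambda$ and to occur for large $\lambda$ \cite{BC}. To the best of our knowledge, no smooth solution of finite mass was known to blow up for any $\gamma>2$, and global regularity for arbitrary smooth data was not known for any $\gamma$.

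Our blow-up mechanism has an analogue in the work of Poyato \cite{P} on the kinetic singular Kuramoto model, which builds on \cite{PPS}. In the critical regime of that model the coupling has an attractive jump at the origin. The resulting field has no Lipschitz bound, but it is \textit{one-sided} Lipschitz independently of how concentrated the oscillators are. Combined with a symmetrization over pairs, this gives estimates that remain valid as mass concentrates. Moreover, the attraction does not weaken at short distances, so that identical oscillators in a half circle synchronize in finite time. Equation \eqref{E} contains no attraction between different positions. Our main observation is that it can generate one of exactly this type.

Specifically, place a small cluster of grains in a faster stream. The stream pushes the cluster and slows down while crossing it. If $\gamma>2$, the upstream side of the cluster is then pushed harder than the downstream side. Our first result (Theorem \ref{T-force}) shows that, up to controlled errors, the force on a grain of the cluster is a strictly decreasing function of the mass on its left. Equivalently, the grains attract each other through the kernel $-\sign(x-y)$ with a positive weight. Shadow forces are familiar from Le Sage's theory of gravitation and from the physics of dusty plasmas.

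Our second result (Theorem \ref{T-blowup}) is that this attraction and the internal friction together shrink the cluster to a point in finite time when $\gamma<4$, unless the solution has already lost its regularity. The exponent can be guessed as follows. A cluster with velocity spread $\omega$ oscillates with a period of order $\omega$, and for $\gamma\geq3$ it loses a fraction $\omega^{\gamma-3}$ of its energy per period. Halving $\omega$ then takes a time of order $\omega^{4-\gamma}$, and these times are summable precisely when $\gamma<4$. The stream is arbitrary and the mass of the cluster can be as small as we wish. Hence, in contrast with the particle system, no smallness of the mass prevents collapse.

Our third result (Theorem \ref{T-global}) is global regularity for $\gamma\geq4$. Adding an elementary argument for $\gamma\leq2$, we arrive at the complete answer:
\[
\mbox{\textit{every non-negative $f_0\in C_c^\infty(\RR^2)$ has a global classical solution}}\ \Longleftrightarrow\ \gamma\geq4.
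\]
The proofs use interaction functionals of the type introduced by Bony \cite{B}, which were applied to granular media in \cite{ACI}, and the familiar device of correcting an energy with small cross terms.

The paper is organized as follows. Section \ref{S-prelim} introduces classical solutions and two basic identities. Sections \ref{S-attraction} and \ref{S-collapse} treat the range $2<\gamma<4$: we first derive the induced attraction and then prove collapse. Section \ref{S-other} deals with the ranges $\gamma\geq4$ and $1<\gamma\leq2$. Appendix \ref{A-local} contains the local theory.

We close this introduction with some notation.
\begin{enumerate}
\item Integrals without a domain are taken over $\RR$ in each variable, and $\iint\Theta h$ stands for $\iint\Theta(t,x,v)h(t,x,v)\,dv\,dx$.
\item The spatial density of $h$ is $\rho_h:=\int h\,dv$.
\item The local and total dissipations of $h$ are
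\[
\dd[h](t,x,v):=\int|v-w|^\gamma h(t,x,w)\,dw,\qquad \DD[h](t):=\iint\dd[h]\,h.
\]
\item Given a solution $f$, we write $\frac{D}{Dt}:=\partial_t+v\,\partial_x+F[f]\,\partial_v$.
\end{enumerate}

\section{Classical solutions and symmetrization}\label{S-prelim}

In this section we fix the concept of solution and collect the two identities on which all our estimates rest. Here $\gamma>1$ is arbitrary.

\subsection{Classical solutions}

\begin{defi}
A classical solution on $[0,T)$ is a non-negative function $f\in C^\infty([0,T)\times\RR^2)$ that solves \eqref{E} and whose support in $(x,v)$ is bounded on compact time intervals. Its characteristics are the solutions to $\dot X=V$, $\dot V=F[f](t,X,V)$.
\end{defi}

We shall often transport only a part of the initial datum, by solving
\begin{equation}\label{E-linear}
\partial_th+v\,\partial_xh+\partial_v(F[f]h)=0.
\end{equation}
The support of $h$ moves with the characteristics, and along them
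\begin{equation}\label{E-liouville}
\frac{Dh}{Dt}=-\partial_vF[f]\,h,\qquad -\partial_vF[f]=(\gamma-1)\int|v-w|^{\gamma-2}f(t,x,w)\,dw.
\end{equation}
In particular, $\frac{d}{dt}\iint\Theta h=\iint\frac{D\Theta}{Dt}h$ for any $C^1$ function $\Theta$.

\begin{pro}\label{P-local}
Every non-negative $f_0\in C_c^\infty(\RR^2)$ has a unique maximal classical solution, defined on some interval $[0,T_*)$. Its mass is conserved, and any compact interval that contains the velocities of $\supp f_0$ contains those of $\supp f(t)$. If $\gamma>2$ and $T_*<\infty$, then $f$ is unbounded on $[0,T_*)\times\RR^2$ and $\int_0^{T_*}\|\rho_f(t)\|_\infty\,dt=\infty$.
\end{pro}

The proof is given in Appendix \ref{A-local}.

\subsection{One-sided estimates and interaction functionals}

The following estimates hold at each fixed $(t,x)$. None of them requires a bound on the density.

\begin{lem}\label{L-sym}
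Let $h=h(v)\geq0$ be continuous and supported in a compact interval $J$. For every continuous $\Theta:J\to\RR$,
\begin{equation}\label{E-sym}
\int\Theta F[h]h\,dv=-\frac12\iint\varphi(v-w)\big(\Theta(v)-\Theta(w)\big)h(v)h(w)\,dv\,dw.
\end{equation}
Moreover, the following properties hold:
\begin{enumerate}
\item The integral \eqref{E-sym} vanishes if $\Theta$ is constant, and it is non-positive if $\Theta$ is non-decreasing.
\item Its absolute value is at most $\frac L2\int\dd[h]h\,dv$ if $\Theta$ is $L$-Lipschitz.
\item If $E\in C^2(J)$, $E''\geq\frac12$, and $v\in J$ satisfies $E(w)\leq E(v)$ for all $w\in\supp h$, then $E'(v)F[h](v)\leq-\frac14\dd[h](v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Exchanging $v$ and $w$ gives \eqref{E-sym}, since $\varphi$ is odd. The first two assertions follow. For the third one, Taylor's formula yields $E'(v)(v-w)\geq\frac14(v-w)^2$ for $w\in\supp h$. Multiply by $|v-w|^{\gamma-2}h(w)$ and integrate.
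\end{proof}

\begin{lem}\label{L-bony}
Let $h$ be a smooth compactly supported solution to \eqref{E-linear} and $\psi\in C^\infty(\RR)$. Let $\sigma$ be odd and Lipschitz on $(0,\infty)$, with $\sigma(0^+)=1$ and a.e.\ derivative $\sigma'$. Then
\[
I(t,x,v):=\iint\sigma(x-y)\psi(v-w)h(t,y,w)\,dw\,dy
\]
satisfies
\begin{align*}
\frac{DI}{Dt}={}&2\int(v-w)\psi(v-w)h(t,x,w)\,dw\\
&+\iint\sigma'(x-y)(v-w)\psi(v-w)h(t,y,w)\,dw\,dy\\
&+\iint\sigma(x-y)\psi'(v-w)\big(F[f](t,x,v)-F[f](t,y,w)\big)h(t,y,w)\,dw\,dy.
\end{align*}
\end{lem}

\begin{proof}
Insert \eqref{E-linear} and integrate by parts in $y$ and $w$. The distributional derivative of $\sigma$ is $2\delta_0+\sigma'$.
\end{proof}

\section{Emergence of a one-sided Lipschitz attraction}\label{S-attraction}

In this section we compute the force that a stream exerts on a small cluster. First, we introduce the data and the bounds that we intend to propagate. Second, we show that the incoming stream does not feel the cluster. Finally, we follow the stream across it. Here and in Section \ref{S-collapse} we set
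\[
2<\gamma<4,\qquad \kappa:=\min\{1,4-\gamma\},\qquad p:=2-\frac\kappa2\in\left[\frac32,2\right).
\]

\subsection{The stream and the cluster}

Fix $R>2$ and a non-negative $g_0\in C_c^\infty(\RR^2)$ such that
\begin{equation}\label{E-stream}
\supp g_0\subseteq\RR\times[2,R],\qquad \rho_{g_0}(0)>0.
\end{equation}
Define
\begin{equation}\label{E-m0}
C_R:=\max_{\frac14\leq s\leq R+3}\big(s^{\gamma-2}+(\gamma-1)s^{\gamma-3}\big),\qquad m_0:=\frac1{8C_R},
\end{equation}
and fix a mass $m\in(0,m_0]$. Let $G$ be the classical solution issued from $g_0$ alone. Its velocities stay in $[2,R]$. We choose $\tau_0>0$ such that $G$ exists on $[0,\tau_0]$ and $\rho_G\geq\frac12\rho_{g_0}(0)$ on $[0,\tau_0]\times[-\tau_0,\tau_0]$.

The size of the cluster will be compared with
\begin{equation}\label{E-omega}
\omega(t):=(\omega_0^\kappa-\kappa\vartheta t)^{1/\kappa},\qquad 0\leq t<T:=\frac{\omega_0^\kappa}{\kappa\vartheta},
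\end{equation}
which solves $\dot\omega=-\vartheta\omega^{1-\kappa}$. The parameter $\vartheta\in(0,1]$ will be fixed in Section \ref{S-collapse}.

Positive constants $c,C,c_1,\ldots$ and those implicit in $O(\cdot)$ depend only on $\gamma$, $R$, $g_0$ and $m$. The number $\omega_0\in(0,\frac18]$ is chosen last, and all statements below hold for $\omega_0$ small enough in terms of the other parameters. In particular, $T$ is as small as needed. We may also assume that $t_0:=8\omega_0^2<T$, that $\omega(t_0)\geq\omega_0/2$, and that
\begin{equation}\label{E-slow}
\omega(\tau)\leq2\omega(t)\quad\mbox{whenever}\quad 0\leq\tau\leq t\leq\tau+8\omega(t)^2.
\end{equation}

Let $h_0\in C_c^\infty(\RR^2)$ be any non-negative function with
\begin{equation}\label{E-cluster}
\iint h_0=m,\qquad \supp h_0\subseteq[-\omega_0^4,\omega_0^4]^2.
\end{equation}
Let $f$ be the maximal solution issued from $f_0=g_0+h_0$. We split it as $f=g+h$, where the \textit{stream} $g$ and the \textit{cluster} $h$ solve \eqref{E-linear} with data $g_0$ and $h_0$. Set
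\begin{gather*}
\bar x(t):=\frac1m\iint xh,\qquad u(t):=\frac1m\iint vh,\qquad \xi:=x-\bar x(t),\qquad \eta:=v-u(t),\\
K(t):=\iint\eta^2h,\qquad A(t):=\iint|\xi|h,\qquad z(t,x):=\int_{-\infty}^x\rho_h(t,y)\,dy.
\end{gather*}
The law of $z(t,\cdot)$ under $h(t)$ is the Lebesgue measure on $[0,m]$. By Lemma \ref{L-sym},
\begin{equation}\label{E-center}
\dot{\bar x}=u,\qquad m\dot u=\iint F[g]h.
\end{equation}

\begin{defi}\label{D-confined}
Let $t_1<\min\{T,T_*\}$. We say that the solution is confined on $[0,t_1]$ if, for every $t\in[0,t_1]$,
\begin{gather}
\supp g(t)\subseteq\RR\times[1,R+1],\qquad g\leq2\|g_0\|_\infty,\qquad |u|\leq\tfrac14,\tag{C1}\label{C1}\\
|\eta|\leq\omega\ \mbox{ and }\ |\xi|\leq\omega^2\ \mbox{ on }\supp h(t),\tag{C2}\label{C2}\\
K+A\leq\omega^{2p}.\tag{C3}\label{C3}
\end{gather}
\end{defi}

Until the proof of Theorem \ref{T-blowup}, we assume that the solution is confined on $[0,t_1]$. Then the velocities of the cluster satisfy $|v|\leq\frac12$. Also, $F[g]$ and $\partial_vF[g]$ are $O(1)$ for $|v|\leq R+2$, and hence $\dot u=O(1)$.

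\subsection{A priori estimates}

\begin{lem}\label{L-separation}
The following properties hold on $[0,t_1]$:
\begin{enumerate}
\item Along any characteristic whose velocity lies in $[1,R+1]$ at some time,
\[
\int_0^{t_1}\big(|F[f]|+|\partial_vF[f]|\big)\,dt\leq\frac14.
\]
In particular, its velocity stays in $[\frac34,R+\frac54]$.
\item On $\supp h(t)$ we have $|v|\leq\omega_0^4+Ct$ and $|x|\leq\omega_0^4+t(\omega_0^4+Ct)$.
\end{enumerate}
Consequently, $\supp g(t)\subseteq\RR\times[\frac74,R+\frac14]$, $g\leq e^{1/4}\|g_0\|_\infty$ and $|u|\leq\frac18$.
\end{lem}

\begin{proof}
Let $(X,V)$ be such a characteristic, and let $\zeta(t):=z(t,X(t))$ be the mass of the cluster behind it. As long as $V\in[\frac34,R+\frac54]$, we have $V-w\in[\frac14,R+2]$ for all velocities $w$ of the cluster, and
\begin{equation}\label{E-zeta}
\dot\zeta=\int(V-w)h(t,X,w)\,dw\geq0.
\end{equation}
Therefore $|F[h]|+|\partial_vF[h]|\leq C_R\dot\zeta$ along the characteristic. Since $0\leq\zeta\leq m$, the integral of $|F[f]|+|\partial_vF[f]|$ over such a time interval is at most $C_Rm+CT<\frac14$. Hence $V$ cannot reach the endpoints of $[\frac34,R+\frac54]$, and the first assertion follows.

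For the second one, let $C$ bound $|F[g]|$ on $\supp h$. The function $(|v|-\omega_0^4-Ct)_+^2$ is convex in $v$. By Lemma \ref{L-sym}, its integral against $h$ is non-increasing, and it vanishes at $t=0$. This gives the bound on $v$, and the bound on $x$ follows by integration. The last statement is a consequence of both assertions and \eqref{E-liouville}.
\end{proof}

\begin{lem}\label{L-upstream}
Set $x_-(t):=\bar x(t)-\omega(t)^2$. Then $g(t,x,v)=G(t,x,v)$ for $t\in[0,t_1]$ and $x\leq x_-(t)$.
\end{lem}

\begin{proof}
In the region $x\leq x_-(t)$ we have $h=0$, so that $F[f]=F[g]$. Let $n(t)$ be the supremum of $|g-G|$ over this region at time $t$. Both functions vanish for $v\notin[1,R+1]$. Notice that
\begin{equation}\label{E-edge}
\dot x_-=u+2\vartheta\omega^{2-\kappa}\leq\tfrac12.
\end{equation}
By Lemma \ref{L-separation}, a backward characteristic issued from the region with $v\in[1,R+1]$ remains in it. Along such a characteristic,
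\[
\frac{D}{Dt}(g-G)=-\partial_vF[g]\,(g-G)-F[g-G]\,\partial_vG-\partial_vF[g-G]\,G=O(n).
\]
Since $n(0)=0$, Gr\"onwall's lemma gives $n\equiv0$.
\end{proof}

\subsection{The induced force}

Let $S=S(\zeta,s)$ be the solution to
\[
\partial_\zeta S=-S^{\gamma-2},\qquad S(0,s)=s.
\]
It is the speed of a grain that enters a cluster at rest with speed $s$, after it has crossed a mass $\zeta$. By \eqref{E-m0}, $S$ is well defined and $|S-s|\leq\frac18$ for $|\zeta|\leq m$ and $s\in[\frac12,R+2]$. We also have $\partial_sS=(S/s)^{\gamma-2}$. For $\zeta\in[0,m]$ define
\begin{equation}\label{E-a}
a(t,\zeta):=\int s\,S(\zeta,s)^{\gamma-2}\,G(t,\bar x(t),u(t)+s)\,ds.
\end{equation}

\begin{theo}\label{T-force}
For $t\in[t_0,t_1]$ and $(x,v)\in\supp h(t)$,
\[
F[g](t,x,v)=a(t,z(t,x))+O(|\eta|+\omega^p).
\]
\end{theo}

\begin{proof}
Fix $t$ and $x$, and write $\omega=\omega(t)$, $u=u(t)$ and $z=z(t,x)$. Take any $s$ with $u+s\in[1,R+1]$. Let $(X(\tau),V(\tau))$ be the characteristic through $(x,u+s)$ at time $t$.

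By \eqref{E-edge} and Lemma \ref{L-separation}, $X-x_-$ increases at a rate of at least $\frac14$. At time $t$ it belongs to $[0,2\omega^2]$. Since $t\geq t_0$, there is $t'\in[0,t]$ with
\[
X(t')=x_-(t'),\qquad t-t'\leq8\omega^2.
\]
By \eqref{E-slow}, we have $\omega(t')\leq2\omega$. Also, $u(t')=u+O(\omega^2)$ and $X(t')=\bar x(t)+O(\omega^2)$.

$\bullet$ \textit{Step 1: The grains that are crossed are slow on average.} We claim that
\begin{equation}\label{E-flux}
\int_{t'}^t e(\tau)\,d\tau=O(\omega^p),\quad\mbox{where}\quad e(\tau):=1+\int|w-u|\,h(\tau,X(\tau),w)\,dw.
\end{equation}
Consider the convex function $\chi(w):=((w-u)^2+\omega^4)^{1/2}$, and set
\[
N(\tau):=\int_{X(\tau)}^\infty\int\chi(w)h(\tau,y,w)\,dw\,dy\geq0.
\]
Using \eqref{E-linear}, Lemma \ref{L-sym} and $|\chi'|\leq1$, we obtain
\begin{align*}
\dot N&=-\int(V-w)\chi(w)h(\tau,X,w)\,dw+\int_X^\infty\int\chi'\,(F[h]+F[g])\,h\,dw\,dy\\
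&\leq-\frac14\int\chi(w)h(\tau,X,w)\,dw+C.
\end{align*}
Moreover, $N(t')\leq(mK(t'))^{1/2}+C\omega^2\leq C\omega^p$ by \eqref{C3}. Integration over $[t',t]$ gives \eqref{E-flux}.

$\bullet$ \textit{Step 2: The distribution of the stream.} Set $\varsigma(\tau):=V(\tau)-u\in[\frac12,R+\frac32]$ and $\zeta(\tau):=z(\tau,X(\tau))$. Then $\varsigma(t)=s$, $\zeta(t')=0$ and $\zeta(t)=z$. For the velocities $w$ of the cluster and $k\in\{\gamma-2,\gamma-3\}$, we have $(V-w)^k=\varsigma^k+O(|w-u|)$. Thus \eqref{E-force}, \eqref{E-liouville} and \eqref{E-zeta} yield
\begin{align*}
\dot\varsigma&=-\varsigma^{\gamma-2}\dot\zeta+O(e),\\
-\partial_vF[f]&=(\gamma-1)\varsigma^{\gamma-3}\dot\zeta+O(e)=-(\gamma-1)\frac{\dot\varsigma}{\varsigma}+O(e).
\end{align*}
Divide the first identity by $\varsigma^{\gamma-2}$ and integrate it over $[t',t]$. By \eqref{E-flux},
\[
\varsigma(t')=s_0+O(\omega^p),\quad\mbox{where}\quad s_0:=S(-z,s).
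\]
Integrating the second identity, and using \eqref{E-liouville} and Lemma \ref{L-upstream}, we find
\[
g(t,x,u+s)=G\big(t',X(t'),u+\varsigma(t')\big)\left(\frac{\varsigma(t')}{s}\right)^{\gamma-1}e^{O(\omega^p)}.
\]
Since $G$ is Lipschitz in all its variables, it follows that
\begin{equation}\label{E-profile}
g(t,x,u+s)=G(t,\bar x(t),u+s_0)\left(\frac{s_0}{s}\right)^{\gamma-1}+O(\omega^p),
\end{equation}
uniformly for $u+s\in[1,R+1]$.

$\bullet$ \textit{Step 3: The force.} By \eqref{C1} and \eqref{E-profile},
\begin{align*}
F[g](t,x,v)&=\int_{1-u}^{R+1-u}(s-\eta)^{\gamma-1}g(t,x,u+s)\,ds\\
&=\int_{1-u}^{R+1-u}s_0^{\gamma-1}\,G(t,\bar x(t),u+s_0)\,ds+O(|\eta|+\omega^p).
\end{align*}
We change variables by $s=S(z,s_0)$, so that $ds=(S(z,s_0)/s_0)^{\gamma-2}ds_0$. Since $|s-s_0|\leq\frac18$, the range of $u+s_0$ contains $[2,R]$. Hence the last integral equals $a(t,z)$.
\end{proof}

\begin{cor}\label{C-reduced}
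Set $b(t,\zeta):=a(t,\zeta)-\frac1m\int_0^ma(t,\zeta')\,d\zeta'$. For $t\in[t_0,t_1]$,
\begin{equation}\label{E-b}
-C\leq\partial_\zeta b\leq-c,\qquad |\partial_tb|\leq C,\qquad \int_0^mb(t,\zeta)\,d\zeta=0.
\end{equation}
Moreover, on $\supp h(t)$,
\begin{equation}\label{E-reduced}
\frac{D\xi}{Dt}=\eta,\qquad \frac{D\eta}{Dt}=F[h]+b(t,z(t,x))+\mathfrak r,\qquad |\mathfrak r|\leq C(|\eta|+\omega^p)\leq C\omega.
\end{equation}
\end{cor}

\begin{proof}
Differentiating \eqref{E-a} gives
\[
\partial_\zeta a=-(\gamma-2)\int s\,S(\zeta,s)^{2\gamma-5}\,G(t,\bar x,u+s)\,ds.
\]
Here $\gamma>2$, and $s$ and $S$ range in a fixed compact subset of $(0,\infty)$. Also, $\rho_G(t,\bar x)\geq\frac12\rho_{g_0}(0)$ because $t$ and $|\bar x|$ are at most $\tau_0$. This proves the first property in \eqref{E-b}. The second one follows from the boundedness of $\dot{\bar x}$ and $\dot u$, and the third one holds by definition.

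By \eqref{E-center}, Theorem \ref{T-force} and \eqref{C3}, we have $\dot u=\frac1m\int_0^ma\,d\zeta+O(\omega^p)$. Subtracting this from $F[f]=F[h]+F[g]$ gives \eqref{E-reduced}.
\end{proof}

\begin{rem}
Up to a function of time, the induced field is
\[
b(t,z(t,x))=-\frac12\int\sign(x-y)\,|\partial_\zeta b(t,z(t,y))|\,\rho_h(t,y)\,dy.
\]
This is a weighted version, on the line, of the singular part of the critical coupling in \cite{P}. Its Lipschitz constant is of the order of $\|\rho_h\|_\infty$, which we cannot control. We shall use instead that it is bounded and non-increasing in $x$, with a drop across the cluster that does not depend on the size of the cluster.
\end{rem}

\section{Collapse in finite time}\label{S-collapse}

The aim of this section is to propagate the bounds \eqref{C2} and \eqref{C3}. Friction only dissipates energy where grains with different velocities meet, so we first construct a corrector that detects the encounters forced by the attraction. The corrected energy is then used twice: on average, to obtain \eqref{C3}, and at its maximum over the support, to obtain \eqref{C2}. Each of the two bounds is needed in the proof of the other.

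Throughout, $t\in[t_0,t_1]$. We write $\dd=\dd[h]$, $\DD=\DD[h]$ and $b=b(t,z(t,x))$.

\subsection{Potential energy and corrector}

\begin{defi}
We define the total and individual potential energies by
\[
U(t):=\int B(t,z(t,x))\,dx,\qquad \Phi(t,x):=-\int_{\bar x(t)}^xb(t,z(t,y))\,dy,
\]
where $B(t,\zeta):=\int_0^\zeta b(t,\zeta')\,d\zeta'$.
\end{defi}

\begin{lem}\label{L-potential}
The following properties hold:
\begin{enumerate}
\item $cA\leq U\leq CA$ and $\iint\xi bh=-U$.
\item $c|\xi|-CA\leq\Phi\leq C|\xi|$ and $\xi b\leq-\Phi$.
\item $\frac{d}{dt}\left(\frac12K+U\right)\leq-\frac12\DD+C\omega^{2p}$.
\item $\frac{D}{Dt}\left(\frac12\eta^2+\Phi\right)\leq\eta F[h]+C\omega^p$ on $\supp h(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{E-b}, the function $B$ vanishes at $\zeta=0$ and $\zeta=m$, it is comparable to $\zeta(m-\zeta)$, and $|\partial_tB|\leq C\zeta(m-\zeta)$. Moreover,
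\[
\int z(m-z)\,dx=\frac12\iint|x-y|\rho_h(x)\rho_h(y)\,dx\,dy\in\left[\frac m2A,\,mA\right].
\]
Since $b\rho_h=\partial_x[B(t,z)]$, an integration by parts completes the proof of (1).

For (2), notice that $b(t,0)\geq c$ and $b(t,m)\leq-c$. Thus $-b\geq c-C(m-z)$ and $b\geq c-Cz$. The integrals $\int_{\bar x}^\infty(m-z)\,dy$ and $\int_{-\infty}^{\bar x}z\,dy$ are at most $A$, which gives the lower bound for $\Phi$. The upper bound is clear. Finally, $\partial_x\Phi=-b$ is non-decreasing in $x$ and $\Phi(t,\bar x)=0$, so that $\xi b\leq-\Phi$ by convexity.

Set $j:=\int\eta h\,dv$. Then $(\partial_t+u\partial_x)z=-j$ and $\int|j|\,dx\leq C\omega^p$. Hence
\[
\dot U=\int\partial_tB\,dx-\iint\eta bh,\qquad
\frac{D\Phi}{Dt}=-\eta b-\int_{\bar x}^x(\partial_tb-j\,\partial_\zeta b)\,dy.
\]
The first integral is $O(A)=O(\omega^{2p})$. The last one is $O(|\xi|+\omega^p)=O(\omega^p)$ on $\supp h(t)$. We now use \eqref{E-reduced}. The terms containing $\eta b$ cancel, and $\iint\eta F[h]h=-\frac12\DD$ by Lemma \ref{L-sym}. Since $\iint|\eta\mathfrak r|h\leq C\omega^{2p}$ and $|\eta\mathfrak r|\leq C\omega^2$, we obtain (3) and (4).
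\end{proof}

\begin{lem}\label{L-gap}
The function
\[
W(t,x,v):=\iint|z(t,x)-z(t,y)|\,(v-w)^2h(t,y,w)\,dw\,dy
\]
satisfies $W\geq\frac{m^2}8\eta^2-mK$ and $\iint Wh\geq\frac{m^2}{32}K$.
\end{lem}

\begin{proof}
The first inequality follows from $(v-w)^2\geq\frac12\eta^2-(w-u)^2$ and $\int_0^m|z-\zeta|\,d\zeta\geq\frac{m^2}4$.

For the second one, fix $(x,v)$ and $(y,w)$. The points $(x',v')$ such that $z(x')$ is at a distance of at least $\frac m8$ from both $z(x)$ and $z(y)$ carry a mass of at least $\frac m2$. For these points,
\[
(v-w)^2\leq\frac{16}m\Big(|z(x)-z(x')|(v-v')^2+|z(y)-z(x')|(w-v')^2\Big).
\]
Integrating over them gives $\frac m2(v-w)^2\leq\frac{16}m(W(x,v)+W(y,w))$. We conclude by integrating against $h\otimes h$, for which $(v-w)^2$ has integral $2mK$.
\end{proof}

\begin{lem}\label{L-corrector}
There is $\beta>0$, depending only on $\gamma$, $R$, $g_0$ and $m$, such that
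\[
P(t,x,v):=\iint\sign(x-y)(v-w)^3h(t,y,w)\,dw\,dy+\beta\,\xi\eta
\]
has the following properties:
\begin{enumerate}
\item $|P|\leq C\omega(\eta^2+|\xi|+K)$ and $|\partial_v^2P|\leq C\omega$ whenever $|\eta|\leq\omega$.
\item $\frac{d}{dt}\iint Ph\leq C\omega^\kappa\DD-c(K+A)$.
\item On $\supp h(t)$,
\[
\frac{DP}{Dt}\leq F[h]\,\partial_vP+C\omega^\kappa(\dd+\DD)-c(\eta^2+|\xi|)+C\omega^{2p}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Take $\beta\leq1$. The first assertion follows from $|v-w|\leq2\omega$ and $\iint(v-w)^2h\,dw\,dy=m\eta^2+K$.

Let $I$ be the integral term in $P$. We apply Lemma \ref{L-bony} with $\sigma=\sign$ and $\psi(s)=s^3$, and insert \eqref{E-reduced} at both $(x,v)$ and $(y,w)$. On $\supp h(t)$ we obtain
\[
\frac{DI}{Dt}=F[h]\,\partial_vI+I_1+I_2+I_3+I_4,
\]
where, omitting the time variable,
\begin{align*}
I_1&:=2\int(v-w)^4h(x,w)\,dw,\\
I_2&:=-3\iint\sign(x-y)(v-w)^2F[h](y,w)\,h(y,w)\,dw\,dy,\\
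I_3&:=3\iint\sign(x-y)\big(b(z(x))-b(z(y))\big)(v-w)^2h(y,w)\,dw\,dy,\\
I_4&:=3\iint\sign(x-y)\big(\mathfrak r(x,v)-\mathfrak r(y,w)\big)(v-w)^2h(y,w)\,dw\,dy.
\end{align*}
Since $4-\gamma\geq\kappa$, we have $I_1\leq2(2\omega)^{4-\gamma}\dd\leq C\omega^\kappa\dd$. The function $w\mapsto(v-w)^2$ is $4\omega$-Lipschitz on $[u-\omega,u+\omega]$, so that Lemma \ref{L-sym} gives $|I_2|\leq C\omega\DD$. The monotonicity of $b$ in \eqref{E-b} gives $I_3\leq-c_0W$ for some $c_0>0$. Finally, $|I_4|\leq C\omega(\eta^2+K)$.

On the other hand, $\frac{D}{Dt}(\xi\eta)=\eta^2+\xi F[h]+\xi b+\xi\mathfrak r$. Altogether, as $\omega\leq\omega^\kappa$,
\begin{equation}\label{E-DP}
\begin{split}
\frac{DP}{Dt}\leq{}& F[h]\,\partial_vP+C\omega^\kappa(\dd+\DD)-c_0W+\beta\eta^2+\beta\,\xi b\\
&+C\omega(\eta^2+|\xi|+K).
\end{split}
\end{equation}
We choose $\beta:=\min\{1,c_0m^2/64\}$. For small $\omega_0$, assertion (3) follows from \eqref{E-DP}, Lemma \ref{L-gap}, Lemma \ref{L-potential}(2) and \eqref{C3}.

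To prove (2), integrate \eqref{E-DP} against $h$. The function $\partial_vP$ is $C\omega$-Lipschitz in $v$, so that $\iint F[h]\,\partial_vP\,h=O(\omega\DD)$ by Lemma \ref{L-sym}. The remaining terms are estimated by Lemma \ref{L-gap} and Lemma \ref{L-potential}(1).
\end{proof}

\subsection{Decay of the energy and of the support}

For $\varepsilon\in(0,1]$, set $\delta(t):=\varepsilon\,\omega(t)^{-\kappa}$ and define
\[
\HH(t):=\frac12K+U+\delta\iint Ph,\qquad E(t,x,v):=\frac12\eta^2+\Phi+\delta P+\HH(t).
\]
Since $\kappa\leq1$, we have
\begin{equation}\label{E-delta}
\delta\omega\leq\delta\omega^\kappa=\varepsilon,\qquad 0\leq\dot\delta\,\omega=\kappa\vartheta\,\delta\,\omega^{1-\kappa}\leq\vartheta\delta.
\end{equation}

\begin{pro}\label{P-lyapunov}
If $\varepsilon$ and $\vartheta$ are small enough, depending only on $\gamma$, $R$, $g_0$ and $m$, then:
\begin{enumerate}
\item $c(K+A)\leq\HH\leq C(K+A)$ and, on $\supp h(t)$,
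\[
c(\eta^2+|\xi|)-C\omega^{2p}\leq E\leq C(\eta^2+|\xi|+\omega^{2p}).
\]
\item $\dot\HH\leq-\frac14\DD-c_1\delta\HH+C\omega^{2p}$.
\item At any point where $E(t,\cdot,\cdot)$ attains its maximum over $\supp h(t)$,
\[
\frac{DE}{Dt}\leq-c_1\delta E+C\omega^p.
\]
\end{enumerate}
\end{pro}

\begin{proof}
By Lemma \ref{L-corrector}(1) and \eqref{E-delta}, on $\supp h(t)$ we have
\[
\delta|P|\leq C\varepsilon(\eta^2+|\xi|+K),\qquad \dot\delta|P|\leq C\vartheta\delta(\eta^2+|\xi|+K).
\]
For small $\varepsilon$, the first bound and Lemma \ref{L-potential} give (1). By Lemmas \ref{L-potential}(3) and \ref{L-corrector}(2),
\[
\dot\HH\leq-\left(\tfrac12-C\varepsilon\right)\DD-(c-C\vartheta)\,\delta(K+A)+C\omega^{2p},
\]
which proves (2) for small $\varepsilon$ and $\vartheta$.

Next, we combine (2) with Lemmas \ref{L-potential}(4) and \ref{L-corrector}(3). Since $\delta\omega^{2p}\leq\omega^p$, on $\supp h(t)$ we obtain
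\[
\frac{DE}{Dt}\leq F[h]\,\partial_vE+C\varepsilon\,\dd-\left(\tfrac14-C\varepsilon\right)\DD-(c-C\vartheta)\,\delta(\eta^2+|\xi|)+C\omega^p.
\]
For $|\eta|\leq\omega$ we have $\partial_v^2E\geq1-C\varepsilon\geq\frac12$. Hence, at a maximum point, Lemma \ref{L-sym}(3) yields $F[h]\,\partial_vE\leq-\frac14\dd$. This absorbs the term $C\varepsilon\,\dd$. Now (3) follows from the upper bound for $E$ in (1), after decreasing $c_1$ if necessary.
\end{proof}

We can now state the main result.

\begin{theo}\label{T-blowup}
Let $2<\gamma<4$, let $g_0\in C_c^\infty(\RR^2)$ be non-negative and satisfy \eqref{E-stream}, and let $m\in(0,m_0]$, with $m_0$ as in \eqref{E-m0}. There exist $r_0,C>0$ with the following property. If $r\leq r_0$ and $h_0\in C_c^\infty(\RR^2)$ is any non-negative function of mass $m$ supported in $[-r,r]^2$, then the solution issued from $g_0+h_0$ blows up at a time
\[
T_*\leq C\,r^{\kappa/4},\qquad \kappa=\min\{1,4-\gamma\}.
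\]
Specifically, $f$ is unbounded on $[0,T_*)\times\RR^2$ and $\int_0^{T_*}\|\rho_f(t)\|_\infty\,dt=\infty$.
\end{theo}

\begin{proof}
Fix $\varepsilon$ and $\vartheta$ as in Proposition \ref{P-lyapunov}, with $\vartheta\leq c_1\varepsilon/8$ in addition. By assertion (1) of that result, we can fix $\nu>0$ such that, for small $\omega_0$,
\begin{equation}\label{E-nu}
\HH\leq\nu\omega^{2p}\ \Longrightarrow\ K+A\leq\tfrac12\omega^{2p},\qquad
E\leq\nu\omega^2\ \Longrightarrow\ \eta^2+|\xi|\leq\tfrac12\omega^2.
\end{equation}
Finally, set $\omega_0:=r^{1/4}$, so that \eqref{E-cluster} holds. Assume by contradiction that $T_*>T$, with $T$ as in \eqref{E-omega}.

At $t=0$ the conditions of Definition \ref{D-confined} hold with a strict margin. Suppose that the solution is confined on $[0,t_1]$ for some $t_1<T$. We shall prove that the margin is strict on the whole of $[0,t_1]$. For \eqref{C1}, this is Lemma \ref{L-separation}.

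$\bullet$ \textit{Step 1: The initial layer.} For $t\leq\min\{t_0,t_1\}$, Lemma \ref{L-separation}(2) gives
\[
|\eta|\leq C\omega_0^2\ \mbox{ and }\ |\xi|\leq C\omega_0^4\ \mbox{ on }\supp h(t),\qquad K+A\leq C\omega_0^4.
\]
Since $\omega\geq\omega_0/2$ on this interval and $2p<4$, conditions \eqref{C2} and \eqref{C3} hold strictly. If $t_1\leq t_0$, there is nothing more to prove. Otherwise, since $2<2p<4$, these bounds and Proposition \ref{P-lyapunov}(1) show that
\begin{equation}\label{E-start}
\HH<\nu\omega^{2p}\quad\mbox{and}\quad\max_{\supp h}E<\nu\omega^2\quad\mbox{at }t=t_0.
\end{equation}

$\bullet$ \textit{Step 2: The energy.} Suppose that $\HH=\nu\omega^{2p}$ for the first time at some $t\in(t_0,t_1]$. At that time, Proposition \ref{P-lyapunov}(2) and $2p\vartheta\leq c_1\varepsilon/2$ imply
\[
0\leq\frac{d}{dt}\big(\HH-\nu\omega^{2p}\big)\leq-(c_1\varepsilon-2p\vartheta)\,\nu\omega^{2p-\kappa}+C\omega^{2p}<0,
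\]
provided that $\omega_0$ is small. This is a contradiction, so $\HH<\nu\omega^{2p}$ on $[t_0,t_1]$.

$\bullet$ \textit{Step 3: The support.} The set $\supp h(t)$ is the image of the compact set $\supp h_0$ under the flow. Thus $\max_{\supp h(t)}E$ is continuous in $t$. Suppose that it equals $\nu\omega^2$ for the first time at some $t\in(t_0,t_1]$. Along the characteristic through a maximum point, $E-\nu\omega^2$ is negative on $[t_0,t)$ and vanishes at $t$. By Proposition \ref{P-lyapunov}(3),
\[
0\leq\frac{D}{Dt}\big(E-\nu\omega^2\big)\leq-(c_1\varepsilon-2\vartheta)\,\nu\omega^{2-\kappa}+C\omega^p<0
\]
for small $\omega_0$, because $p>2-\kappa$. This is again a contradiction.

$\bullet$ \textit{Step 4: Conclusion.} By \eqref{E-nu}, conditions \eqref{C2} and \eqref{C3} hold strictly on $[t_0,t_1]$ as well. None of the smallness requirements on $\omega_0$ depends on $t_1$ or on $h_0$. By continuity, the solution is therefore confined on $[0,t_1]$ for every $t_1<T$. Then \eqref{C3} gives $A(T)=0$, which means that $h(T)$ is concentrated on the line $x=\bar x(T)$. This is impossible for a continuous function of mass $m>0$.

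Hence $T_*\leq T=r^{\kappa/4}/(\kappa\vartheta)$. The last statement follows from Proposition \ref{P-local}.
\end{proof}

\begin{cor}\label{C-dense}
Let $2<\gamma<4$ and $\epsilon>0$.
\begin{enumerate}
\item For every non-negative $\bar f\in L^1(\RR^2)$ there is a non-negative $f_0\in C_c^\infty(\RR^2)$ with $\|f_0-\bar f\|_{L^1}\leq\epsilon$ and $T_*\leq\epsilon$.
\item For every $M>0$ there is a non-negative $f_0\in C_c^\infty(\RR^2)$ of mass $M$ with $T_*\leq\epsilon$.
\end{enumerate}
\end{cor}

\begin{proof}
Approximate $\bar f$ within $\epsilon/2$ by a non-zero, non-negative $g_0\in C_c^\infty(\RR^2)$. Equation \eqref{E} is invariant under translations and Galilean transformations, so we may assume \eqref{E-stream} for some $R$. Then apply Theorem \ref{T-blowup} with $m\leq\epsilon/2$ and $r$ small. For the second assertion, take $R=3$, $m<\min\{m_0,M\}$, and $g_0$ of mass $M-m$.
\end{proof}

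\begin{rem}
The proof bounds the lifespan by the time at which the whole cluster would reach a point. A singularity may form earlier in a part of the cluster, and we do not determine the profile of the solution at $T_*$.
\end{rem}

\section{The remaining regimes}\label{S-other}

This section shows that the upper bound on $\gamma$ in Theorem \ref{T-blowup} is optimal, and completes the picture for small exponents. Let $f$ be a maximal classical solution of mass $M>0$, with $|v|\leq R$ on its support. Consider
\[
\mathcal A(t):=\iint|x-y|\rho_f(t,x)\rho_f(t,y)\,dx\,dy,\qquad \beta_f(t,x,v):=\int(v-w)^2f(t,x,w)\,dw.
\]
By the continuity equation,
\[
\dot{\mathcal A}=\iiiint\sign(x-y)(v-w)f(t,x,v)f(t,y,w)\,dv\,dw\,dx\,dy.
\]
Apply Lemma \ref{L-bony} with $\sigma=\sign$ and $\psi(s)=s$. The force terms disappear by Lemma \ref{L-sym}(1), and we recover Bony's identity
\begin{equation}\label{E-bony}
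\ddot{\mathcal A}=2\iint\beta_ff,\qquad |\dot{\mathcal A}|\leq2RM^2.
\end{equation}

\subsection{Global regularity for \texorpdfstring{$\gamma\geq4$}{gamma at least 4}}

\begin{theo}\label{T-global}
If $\gamma\geq4$, then $T_*=\infty$ for every non-negative $f_0\in C_c^\infty(\RR^2)$.
\end{theo}

\begin{proof}
Assume that $T_*<\infty$. On the support of $f$, we have
\begin{equation}\label{E-quadratic}
|\partial_vF[f]|\leq(\gamma-1)(2R)^{\gamma-4}\beta_f,\qquad |F[f]|\leq(2R)^{\gamma-3}\beta_f.
\end{equation}

$\bullet$ \textit{Step 1: Mass does not concentrate.} We first recall the entropy bound of \cite{ACI}. By \eqref{E-liouville}, \eqref{E-quadratic} and \eqref{E-bony},
\begin{align*}
\iint f(t)\log f(t)-\iint f_0\log f_0&=-\int_0^t\iint\partial_vF[f]\,f\\
&\leq(\gamma-1)(2R)^{\gamma-4}\,2RM^2.
\end{align*}
The supports of $f(t)$, $t<T_*$, lie in a fixed bounded set. Hence $\iint f\log_+f$ is bounded and the functions $f(t)$ are uniformly integrable. Consequently, there is $\ell>0$ such that
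\begin{equation}\label{E-smallmass}
(2R)^{\gamma-3}\int_{x-\ell}^{x+\ell}\rho_f(t,y)\,dy\leq1\qquad\mbox{for all }x\in\RR,\ t<T_*.
\end{equation}

$\bullet$ \textit{Step 2: A bound along each characteristic.} Apply Lemma \ref{L-bony} with $h=f$, $\psi(s)=s$ and $\sigma(y)=\sign(y)(1-|y|/\ell)_+$. The term containing $F[f](t,y,w)$ vanishes by Lemma \ref{L-sym}(1). On the support of $f$, \eqref{E-quadratic} and \eqref{E-smallmass} give
\[
\frac{DI}{Dt}\geq2\beta_f-\frac{4R^2M}\ell-|F[f]|\int_{x-\ell}^{x+\ell}\rho_f\,dy\geq\beta_f-\frac{4R^2M}\ell.
\]
Since $|I|\leq2RM$, every characteristic issued from $\supp f_0$ satisfies
\[
\int_0^{T_*}\beta_f(t,X(t),V(t))\,dt\leq4RM+\frac{4R^2MT_*}{\ell}.
\]
By \eqref{E-liouville} and \eqref{E-quadratic}, $f$ is bounded on $[0,T_*)\times\RR^2$. This contradicts Proposition \ref{P-local}.
\end{proof}

\subsection{Blow-up for \texorpdfstring{$1<\gamma\leq2$}{gamma at most 2}}

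In this range no stream is needed. The argument is elementary and is included for completeness; compare with \cite{AC} for $\gamma=2$.

\begin{pro}\label{P-small}
Let $1<\gamma\leq2$. If $\dot{\mathcal A}(0)+(2R)^{4-\gamma}M/2<0$, then $T_*<\infty$. Such data exist with any prescribed mass.
\end{pro}

\begin{proof}
Lemma \ref{L-sym} gives $\frac{d}{dt}\iint v^2f=-\DD[f]$, so that $\int_0^{T_*}\DD[f]\,dt\leq R^2M$. Since $\iint\beta_ff\leq(2R)^{2-\gamma}\DD[f]$, identity \eqref{E-bony} yields
\[
\dot{\mathcal A}(t)\leq\dot{\mathcal A}(0)+(2R)^{4-\gamma}M/2<0.
\]
As $\mathcal A\geq0$, the lifespan is finite.

Now take any smooth compactly supported $\bar f\geq0$ of mass $M$ with $\dot{\mathcal A}(0)<0$, and set $f_0(x,v):=\mu^{-1}\bar f(x,v/\mu)$. Both $\dot{\mathcal A}(0)$ and $R$ are multiplied by $\mu$. Since $4-\gamma>1$, the condition holds for small $\mu$.
\end{proof}

Corollary \ref{C-dense}, Theorem \ref{T-global} and Proposition \ref{P-small} together give the announced threshold.

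\begin{cor}
Let $\gamma>1$ and $M>0$. All non-negative data $f_0\in C_c^\infty(\RR^2)$ of mass $M$ generate global classical solutions to \eqref{E} if, and only if, $\gamma\geq4$.
\end{cor}

\appendix

\section{Local theory and continuation}\label{A-local}

In this appendix we prove Proposition \ref{P-local}. Local well-posedness is standard (see \cite{BCP,A} for related statements), so we only record the estimates behind it. We write $F=F[f]$.

$\bullet$ \textit{Step 1: Local well-posedness.} Both $\varphi$ and $\varphi'$ are locally integrable. Hence, on any bounded range of velocities,
\begin{equation}\label{E-tame}
\|F\|_{C^k}+\|\partial_vF\|_{C^k}\leq C_k\|f\|_{C^k},\qquad k\geq0.
\end{equation}
Differentiate the equation, integrate along characteristics and interpolate the intermediate derivatives. This gives
\[
\|f(t)\|_{C^k}\leq\|f_0\|_{C^k}+C_k\int_0^t(1+\|f\|_{C^1})\|f\|_{C^k}\,d\tau.
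\]
By \eqref{E-tame} with $k=0$, the difference of two solutions obeys a linear Gr\"onwall inequality in the uniform norm, with a coefficient controlled by their $C^1$ norms. The usual iteration on \eqref{E-linear} then provides a unique classical solution, which can be continued as long as its support and its $C^1$ norm stay bounded.

Mass is conserved by \eqref{E}. By Lemma \ref{L-sym}, $\iint\chi(v)f$ is non-increasing for every convex $\chi\in C^1(\RR)$. Taking for $\chi$ the squared distance to an interval proves the assertion on the velocities. In particular, the support stays bounded on bounded time intervals.

$\bullet$ \textit{Step 2: Continuation.} Let $\gamma>2$, and assume that $T_*<\infty$ and that $f$ is bounded. In this step the constants depend on that bound and on the range of velocities. Set $L(t):=\|\partial_xf(t)\|_\infty+\|\partial_vf(t)\|_\infty$. By \eqref{E-tame}, on the support of $f$,
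\[
\frac{D}{Dt}\partial_vf=O(L),\qquad \frac{D}{Dt}\partial_xf=-\partial_xF\,\partial_vf+O(L).
\]
To remove the quadratic term, put $k(s):=|s|^{\gamma-2}$ and $Z:=\int k(v-w)f(t,x,w)\,dw$. Since $\varphi(s)=s\,k(s)$, equation \eqref{E} gives
\[
\frac{DZ}{Dt}=-\partial_xF+\int k'(v-w)\big(F(t,x,v)-F(t,x,w)\big)f(t,x,w)\,dw.
\]
Both $Z$ and the last integral are bounded, because $k'$ is locally integrable. Therefore
\[
\frac{D}{Dt}\big(\partial_xf-Z\,\partial_vf\big)=O(L).
\]
It follows that $L(t)\leq CL(0)+C\int_0^tL\,d\tau$. Then $L$ is bounded on $[0,T_*)$, which contradicts Step 1. Hence $f$ is unbounded. Finally, $|\partial_vF|\leq C\rho_f$ on the support of $f$, and \eqref{E-liouville} shows that $\int_0^{T_*}\|\rho_f\|_\infty\,dt=\infty$. \qed

\end{document}
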